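# The sharp time horizon for homogenization of waves in a random medium

Claude

*Autonomous unpublished manuscript*

**Abstract.** For short-range random media, the theorem of Benoit and Gloria and its successors homogenize the wave equation up to times at most $\varepsilon^{-d/2}$. For Gaussian media with finite range of dependence and arbitrary contrast, in every dimension $d\ge2$, we prove homogenization for all $t\ll\varepsilon^{-d}$. We also show that this horizon is optimal: at time $\tau\varepsilon^{-d}$ the mean wave is damped according to Rayleigh's law, and we compute the limiting error of the best deterministic approximation.

## 1. Introduction

Let $d\ge2$. Let $\xi$ be white noise on $\mathbb R^d$ and let $c_0\in C_c^\infty(B_1)$ be real. Let $A$ be a $C^2$ map from $\mathbb R$ to symmetric matrices, with bounded derivatives and $\mathrm{Id}\le A\le\Lambda\,\mathrm{Id}$. Set
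$$a=A(c_0*\xi),\qquad L_\varepsilon=-\nabla\cdot a(\cdot/\varepsilon)\nabla,\qquad u_\varepsilon(t)=\cos(t\sqrt{L_\varepsilon})u_0 .$$
These are Gaussian media with compactly supported correlations, one of the main random examples in Benoit–Gloria [BG]. The results below concern scalar equations in this class. They make no claim about periodic, almost periodic or long-range media.

### Previous results

The literature is quoted from memory.

* [BG, Theorems 1 and 2] bound the homogenization error essentially by $\varepsilon+\varepsilon^\ell t\,\mu_\alpha(t/\varepsilon)$, where $\mu_\alpha$ is the growth of the $\ell$-th corrector. For our media this reaches $t\approx\varepsilon^{-\lfloor d/2\rfloor}$. Their Theorem 4 gives ballistic transport on that scale for $d\ge3$.
* Duerinckx–Gloria–Ruf (*A spectral ansatz for the long-time homogenization of the wave equation*) obtain full two-scale expansions. Duerinckx–Gloria (*Large-scale dispersive estimates for acoustic operators*) deduce dispersive bounds. These are the best results I know for this setting. They rely on corrector expansions and do not go beyond $t=\varepsilon^{-d/2}$.
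* For $d=1$, Schäffner–Schweizer found the horizon $\varepsilon^{-1}$ in an impedance-matched model.
* For the elliptic problem, Duerinckx (*Non-perturbative approach to the Bourgain–Spencer conjecture*) described ensemble averages to order almost $d$.
* The kinetic limits I know (Spohn, Erdős–Yau, Lukkarinen–Spohn) assume weak disorder.

### New results

Let $\mu_k$ be the spectral measure of the constant $1$ for the operator $-(\nabla+ik)\cdot a(\nabla+ik)$ on square-integrable stationary fields. It is a probability measure on $[0,\infty)$, even and weakly continuous in $k$. For $k\ne0$, define its centre $\lambda_*(k)\ge0$ by
$$\int\arctan\frac{\lambda-\lambda_*(k)}{|k|^{d+2}}\,d\mu_k(\lambda)=0 .$$
The function $\lambda_*$ is continuous. Put $\Omega_\varepsilon(k)=\varepsilon^{-1}\sqrt{\lambda_*(\varepsilon k)}$.

Let $\bar a$ be the homogenized matrix, $\phi_p$ the first corrector, and $\mathcal Wp=p+\nabla\phi_p$. A superscript $(s)$ means evaluation at the noise $s\xi+\sqrt{1-s^2}\,\xi'$, where $\xi'$ is an independent copy of $\xi$. Set
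$$M=\int c_0\,\mathcal W^TA'(c_0*\xi)\,\mathcal W\,dx,\qquad Q(p,k)=\int_0^1\mathbb E\big[(p\cdot M^{(s)}k)(p\cdot Mk)\big]ds .$$
On $S=\{\omega:\omega\cdot\bar a\omega=1\}$, define $\sigma$ by $(2\pi)^{-d}dp=r^{d-1}dr\,d\sigma(\omega)$ for $p=r\omega$. Finally, set
$$\gamma(k)=\frac\pi2(k\cdot\bar ak)^{d/2}\int_SQ(\omega,k)\,d\sigma(\omega),\qquad \Gamma(k)=\frac{\gamma(k)}{2\sqrt{k\cdot\bar ak}} .$$
The rate $\Gamma$ is homogeneous of degree $d+1$, which is Rayleigh's law.

The chaos expansion gives $Q(p,k)\ge(\mathbb E[p\cdot Mk])^2$. Taking $p$ parallel to $k$ shows that **$\Gamma(k)>0$ for all $k\neq0$ if $\int c_0\ne0$ and $A'$ is positive definite.**

Write $\vartheta(r)=r$ if $d\ge3$, and $\vartheta(r)=r\log(2+1/r)$ if $d=2$. The Fourier transform is unitary, and functions of $k$ act as Fourier multipliers.

**Theorem 1.** Let $0<\varepsilon\le1$ and $t\ge0$.

**(a) Homogenization for $t\ll\varepsilon^{-d}$.**
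$$\mathbb E\big[\|u_\varepsilon(t)-\cos(t\Omega_\varepsilon)u_0\|_{L^2}^2\big]^{1/2}\le C\big(\vartheta(\varepsilon)+(\varepsilon^dt)^{1/2}\big)\|u_0\|_{H^{(d+1)/2}} .$$

**(b) A local effective equation.** There is an even real polynomial $P(k)=k\cdot\bar ak+O(|k|^4)$ of degree at most $d+1$ with the following property. Fix $C_0$ such that $\tilde P=P+C_0|k|^{2d}\ge0$. Let $v_\varepsilon$ solve $\partial_t^2v_\varepsilon+\varepsilon^{-2}\tilde P(-i\varepsilon\nabla)v_\varepsilon=0$ with data $(u_0,0)$. Then for every $\delta>0$,
$$\mathbb E\big[\|u_\varepsilon(t)-v_\varepsilon(t)\|_{L^2}^2\big]^{1/2}\le C_\delta\big(\vartheta(\varepsilon)+(\varepsilon^dt)^{1/2}+\varepsilon^{d-\delta}t\big)\|u_0\|_{H^{d+1}} .$$

**(c) The Rayleigh time.** Let $u_0\in L^2$ and $t=\tau\varepsilon^{-d}$ with $\tau>0$ fixed. As $\varepsilon\to0$,
$$\|\mathbb Eu_\varepsilon(t)-e^{-\tau\Gamma}\cos(t\Omega_\varepsilon)u_0\|_{L^2}\to0,$$
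$$\mathbb E\|u_\varepsilon(t)-\mathbb Eu_\varepsilon(t)\|_{L^2}^2\to\frac12\int\big(1-e^{-2\tau\Gamma(k)}\big)|\hat u_0(k)|^2dk .$$

**(d) Ballistic transport.** For every nonzero Schwartz function $u_0$ and every $\tau>0$ there are $c,C>0$ such that, for small $\varepsilon$ and all $t\le\tau\varepsilon^{-d}$,
$$\mathbb E\big[\||x|u_\varepsilon(t)\|_{L^2}^2\big]^{1/2}\ge ct-C .$$

The mean is the best deterministic approximation. So when $\Gamma>0$, part (c) shows that no deterministic approximation is valid at time $\tau\varepsilon^{-d}$. Letting $\tau\to0$ shows that the factor $(\varepsilon^dt)^{1/2}$ and the Sobolev exponent in (a) are optimal.

Part (b) passes the dispersive time $\varepsilon^{-2}$ already for $d=3$, whereas [BG] needs $d>4$. In the terminology of [BG], part (d) gives transport of order $d-1$ instead of $\lfloor d/2\rfloor-1$, and it includes $d=2$.

Theorem 1 follows from a description of $\mu_k$.

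**Theorem 2.** For small $k\ne0$:

1. $\mu_k(|\lambda-\lambda_*(k)|>h)\le C\big(\vartheta(|k|)^2+|k|^{d+2}/h\big)$ for all $h>0$.
2. $|\lambda_*(k)-P(k)|\le C_\delta|k|^{d+2-\delta}$ for all $\delta>0$.
3. If $k\to0$ and $k/|k|\to e$, the law of $(\lambda-\lambda_*(k))/|k|^{d+2}$ under $\mu_k$ converges to the Cauchy law with characteristic function $x\mapsto\exp(-\gamma(e)|x|)$.

### Method and credit

The energy scattered by one random cell is proportional to the local density of states, and the Gaussian Poincaré inequality adds these energies. Conversely, weak scattering bounds the density of states through a virial identity. Closing this loop replaces the hierarchy of correctors.

Several ideas are borrowed:

* Combining sensitivity estimates with large-scale regularity is due to Gloria, Neukamm and Otto.
* $Q$ is the fluctuation tensor of Mourrat–Otto and Duerinckx–Gloria–Otto.
* The Schur-complement symbol appears in work of Sigal and Bourgain.
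* The descent in the spectral parameter comes from local laws for random matrices (Erdős–Schlein–Yau).
* Combining concentration with restriction estimates follows the work of Black–Drogin–Hernández on the weakly disordered Anderson model.

## 2. Tools

Write $L=L_\varepsilon$ and $R=R(z)=(L-z)^{-1}$. Unless stated otherwise, $\varepsilon$ is small and
$$z=1\pm i\eta,\qquad\varepsilon^d\le\eta\le1 .$$
An unlabelled norm is that of $L^2(\mathbb R^d)$, or that of $L^2(\mathbb P)$ for stationary fields, or an operator norm. Inner products are antilinear in the first slot. With $\operatorname{av}$ denoting an average, set
$$[f]_r(y)=\big(\operatorname{av}_{B_r(y)}|f|^2\big)^{1/2},\qquad w(x)=\langle x\rangle^{-d-1},\qquad\|f\|_{w,y}^2=(w*|f|^2)(y).$$
We write $\|f\|_w=\|f\|_{w,0}$. Sums over $r$ run over dyadic numbers.

### 2.1 Quoted results

**(H) Qualitative homogenization** (Kozlov; Papanicolaou–Varadhan). Almost surely, $\varepsilon\phi_p(\cdot/\varepsilon)\to0$ in $L^2_{\rm loc}$. Also almost surely, if $u_\varepsilon\rightharpoonup u$ in $H^1_{\rm loc}$ and $L_\varepsilon u_\varepsilon\to f$ in $L^2_{\rm loc}$, then $-\nabla\cdot\bar a\nabla u=f$.

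**(R) Large-scale Lipschitz regularity** (Armstrong–Smart; Gloria–Neukamm–Otto; see Armstrong–Kuusi–Mourrat, *Quantitative Stochastic Homogenization and Large-Scale Regularity*, Chapter 3). There is a random variable $r_*\ge1$, with all moments finite, such that $[\nabla v]_r(0)\le C[\nabla v]_{r'}(0)$ whenever $r_*\le r\le r'$ and $\nabla\cdot a\nabla v=0$ in $B_{r'}$.

**(G) Gaussian calculus.** Let $F,F'$ be Hilbert-valued and Malliavin differentiable, and put $|DF|^2=\int\|D_yF\|^2dy$. For $p\ge2$,
$$\mathbb E\|F-\mathbb EF\|^p\le C_p\mathbb E|DF|^p,\qquad \operatorname{Cov}(F',F)=\int_0^1\mathbb E\int\langle(D_yF')^{(s)},D_yF\rangle\,dy\,ds .$$
For real $F$, Gross's inequality states $\operatorname{Ent}(F^2)\le2\mathbb E|DF|^2$.

**(ST) Stein–Tomas.** For $d\ge2$, $\|\hat f\|_{L^2(\Sigma)}\le C\|f\|_{L^{6/5}}$, uniformly over hypersurfaces $\Sigma$ in a small $C^\infty$ neighbourhood of a compact family of ellipsoids.

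### 2.2 Crude bounds and truncation

We have $\|R\|_{H^{-1}\to H^1}\lesssim1/\eta$. Conjugating $L$ by $\langle c\eta(x-y)\rangle^\beta$ changes it by $O_\beta(c\eta)$ as a map $H^1\to H^{-1}$. Hence $R$ maps $H^{-1}$ to $H^1$ with any polynomial weight, with a deterministic norm at most $\varepsilon^{-C}$. We call these the *crude bounds*.

For deterministic $\Theta$, write $X\prec\Theta$ if $\|X\|_{L^p(\mathbb P)}\le C_{p,\delta}\varepsilon^{-\delta}\Theta$ for all $p<\infty$ and $\delta>0$, uniformly in the other parameters. This relation respects products and integrals. A quantity is *negligible* if it is $\prec\varepsilon^n$ for every $n$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability.

We often use the following **truncation rule**. Suppose that $X(y)\prec\Theta\le\varepsilon^{-C}$, and that $W(y)\ge0$ has a deterministic majorant with integral at most $\varepsilon^{-C}$. Then, for each $\delta>0$,
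$$\int|X|W\le\varepsilon^{-\delta}\Theta\int W+\text{negligible}.$$
Indeed, $X1_{|X|>\varepsilon^{-\delta}\Theta}$ is negligible by Markov's inequality. The same rule holds without the integral. In every application the majorant comes from the crude bounds.

### 2.3 Local estimates

Let $Y(y)\ge1$ be the best constant such that $[\nabla v]_r(y)\le Y(y)[\nabla v]_{r'}(y)$ whenever $\varepsilon\le r\le r'$ and $Lv=0$ in $B_{r'}(y)$. This field is stationary, and $Y(0)\lesssim r_*^{d/2}$ does not depend on $\varepsilon$.

There is a constant $C$ such that, for each fixed $\theta>0$,
$$\operatorname{av}_{B_\theta}Y^4\le C\quad\text{w.o.p.}\tag{1}$$
To see this, define $Y'\le Y$ by restricting to $r'\le\sqrt\varepsilon$. By (R), $Y(y)\le CY'(y)$ w.o.p. The field $Y'$ has range of dependence $O(\sqrt\varepsilon)$ and bounded moments. By Rosenthal's inequality, the fluctuation of $\operatorname{av}_{B_\theta}Y'^4$ is $O_{p,\theta}(\varepsilon^{d/4})$ in each $L^p$. This gives (1).

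**Lemma 3.** All averages below are centred at $y$. If $Lv=F$ in $B_\theta(y)$ with $\theta\in[2\varepsilon,1]$ dyadic, then
$$[\nabla v]_\varepsilon\lesssim Y\Big(\theta^{-1}[v]_\theta+\sum_{\varepsilon\le r\le\theta}r[F]_r\Big).\tag{2}$$
If $|z|\le2$ and $(L-z)u=f$ in $B_1(y)$, then for dyadic $s\le1$,
$$[u]_s\lesssim[u]_1+\sum_{s\le r\le1}r^2[f]_r,\qquad[\nabla u]_\varepsilon\lesssim Y\Big([u]_1+\sum_{\varepsilon\le r\le1}r[f]_r\Big).\tag{3}$$
The last sum is $\lesssim\min\big(\|f\|_{L^\infty(B_1(y))},\ \varepsilon^{-d/2}\vartheta(\varepsilon)\|f\|_{w,y}\big)$.

*Proof.* Let $v_r\in H_0^1(B_r)$ solve $Lv_r=F$. Then $[\nabla v_r]_r+r^{-1}[v_r]_r\lesssim r[F]_r$. The functions $v-v_\theta$ and $v_{2r}-v_r$ are $L$-harmonic in $B_\theta$ and $B_r$ respectively. Telescoping down to $r\approx\varepsilon$, with Caccioppoli's inequality for the first term, gives (2).

The operator $L-z$ is coercive on $H_0^1(B_r)$ for $r\le1$, because the first Dirichlet eigenvalue exceeds $5r^{-2}$. Solutions of $(L-z)v=0$ in $B_r$ satisfy $[v]_s\lesssim[v]_r$, by De Giorgi's bound for the subsolution $|v|$. The same telescoping therefore gives the first estimate in (3). It implies
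$$\sum_{\varepsilon\le r\le\theta}r[u]_r\lesssim\theta[u]_1+\sum_{\varepsilon\le r\le1}r^3[f]_r .\tag{4}$$
Now (2) with $F=zu+f$ gives the second estimate. The final assertion uses $[f]_r\lesssim r^{-d/2}\|f\|_{w,y}$. ∎

Fix a smooth radial cutoff $0\le\chi_1\le1$, equal to $1$ on $B_1$ and supported in $B_2$. Let $g$ be the convolution kernel of the multiplier $\chi=\chi_1(\cdot/k_0)$, and let $g_x=g(\cdot-x)$.

Suppose $(L-z)u=f$ on $\mathbb R^d$ and $\|u\|_w<\infty$. By Caccioppoli's inequality,
$$\|u-g*u\|_{w,y}\lesssim k_0^{-1}\|\nabla u\|_{w,y}\lesssim k_0^{-1}(\|u\|_{w,y}+\|f\|_{w,y}).$$
We fix $k_0\ge2$ large enough to absorb the first term on the right. Then
$$\|u\|_{w,y}\lesssim\|g*u\|_{w,y}+\|f\|_{w,y}.\tag{5}$$

Define the **local density of states** and its local average by
$$\rho(x)=\eta\|Rg_x\|^2,\qquad\tilde\rho=1+w*\rho .$$
Since $(g*Rf)(x)=\langle R^*g_x,f\rangle$, estimate (5) gives
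$$\|Rf\|_{w,y}\lesssim(\tilde\rho(y)/\eta)^{1/2}\|f\|.\tag{6}$$

Put $X_j(y)=\eta^j\|1_{B_\varepsilon(y)}\nabla R^{j+1}\|$, which is the same for $z$ and $\bar z$. Then
$$X_0^2\lesssim Y^2\Big(\frac{\varepsilon^d\tilde\rho}\eta+\vartheta(\varepsilon)^2\Big),\qquad X_j\lesssim_jY|\log\varepsilon|\Big(\Big(\frac{\varepsilon^d\tilde\rho}\eta\Big)^{1/2}+\varepsilon^{j+1}\Big).\tag{7}$$
The first bound follows from (3) and (6). For the second, let $\|f\|=1$ and $f_j=(\eta R)^jf$, so that $\|f_j\|\le1$. By induction, (6) and the first part of (3) give $[f_j]_r\lesssim(\tilde\rho/\eta)^{1/2}+r^{j-d/2}$. Then apply the second part of (3) to $Rf_j$.

We take Malliavin derivatives with respect to the rescaled unit white noise. Thus $D_yR=-RV_yR$, where
$$V_y=-\nabla\cdot\varepsilon^{-d/2}c_0\big(\tfrac{\cdot-y}\varepsilon\big)\,A'(c_0*\xi)\big(\tfrac\cdot\varepsilon\big)\nabla .$$
Consequently,
$$|\langle v,V_yu\rangle|\lesssim\varepsilon^{d/2}[\nabla v]_\varepsilon(y)[\nabla u]_\varepsilon(y),\qquad\eta^j\|R^{j+1}V_yu\|\lesssim X_j(y)[\nabla u]_\varepsilon(y).\tag{8}$$
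A Cameron–Martin shift $h$ changes the coefficients by $O(\|h\|)$ in $L^\infty$. Together with the crude bounds, this gives the Malliavin differentiability of all functionals used below.

### 2.4 Plane waves

Let $\nabla^k=\nabla+ik$, and let $H_k=-\nabla^k\cdot a(\cdot/\varepsilon)\nabla^k$ act on stationary fields. For $z\notin[0,\infty)$ define
$$m(k,z)=\langle1,(H_k-z)^{-1}1\rangle=\int\frac{d\mu_{\varepsilon k}(\lambda)}{\varepsilon^{-2}\lambda-z},\qquad b=b_\varepsilon=\frac1m,\qquad\psi=b\,(H_k-z)^{-1}1 .$$
Then $\mathbb E\psi=1$, $(H_k-z)\psi=b$ and $\|\psi(\bar z)\|=\|\psi(z)\|$. By uniqueness in weighted spaces,
$$U:=e^{ik\cdot x}\psi=b\,Re^{ik\cdot x}.$$

Decompose deterministic Schwartz functions $h,h'$ into plane waves. Stationarity and Plancherel's theorem give
$$\mathbb E\langle R^{(s)}(z')h',R(z)h\rangle=\int\overline{\hat h'(p)m(p,z')}\,\hat h(p)m(p,z)\,\langle\psi^{(s)}(p,z'),\psi(p,z)\rangle\,dp.\tag{9}$$
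Likewise, $\mathbb ER$ is the multiplier $m$. By approximation with resolvents, $\mathbb Ef(L)$ is the multiplier $\int f(\lambda/\varepsilon^2)d\mu_{\varepsilon k}$ for every bounded continuous $f$. Expanding the square, for any bounded deterministic multiplier $\beta$,
$$\mathbb E\|f(L)h-\beta h\|^2=\int|\hat h(k)|^2\int|f(\lambda/\varepsilon^2)-\beta(k)|^2d\mu_{\varepsilon k}(\lambda)\,dk.\tag{10}$$

Apply (G) to $U$ on a unit cube, and use stationarity to move the differentiation point to $0$. If $\psi',U'$ correspond to $(k,z')$, we get
$$\langle\psi'-1,\psi-1\rangle=\int_0^1\mathbb E\langle(D_0U')^{(s)},D_0U\rangle\,ds,\qquad D_0U=-RV_0U.\tag{11}$$
In particular, $\|\psi-1\|^2\le\mathbb E\|D_0U\|^2$. The resolvent identity gives
$$b(z)-b(z')=-(z-z')\big(1+\langle\psi(\bar z')-1,\psi(z)-1\rangle\big).\tag{12}$$

From now on, wave vectors in $m,b,\psi$ satisfy $|k|\le2k_0$. Let $z=1+i\eta$ and $a_\varepsilon=a(\cdot/\varepsilon)$. Testing the equation for $\psi$ with $1$ and with $\psi$ gives
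$$b+z=\langle ik,a_\varepsilon\nabla^k\psi\rangle,\qquad b=\langle\nabla^k\psi,a_\varepsilon\nabla^k\psi\rangle-z\|\psi\|^2 .$$
Hence
$$\operatorname{Im}b=-\eta\|\psi\|^2,\qquad|b|+\|\nabla^k\psi\|\lesssim\|\psi\|\lesssim1/\eta.\tag{13}$$

Differentiating the resolvent in $k$ gives
$$k\cdot\partial_kb=\langle ik\psi(\bar z),a_\varepsilon\nabla^k\psi(z)\rangle+\langle\nabla^k\psi(\bar z),a_\varepsilon ik\psi(z)\rangle .$$
Replacing each undifferentiated $\psi$ by $1$ yields the **virial identity**
$$k\cdot\partial_kb=2(b+z)+O\big(\|\psi-1\|\,\|\psi\|\big).\tag{14}$$

Finally, the $k$-derivatives of $H_k$ are form-bounded by $H_k+1$, uniformly in $\varepsilon$. So all derivatives of $m$ are locally bounded for $z\notin[0,\infty)$. By (H) and Arzelà–Ascoli,
$$b_\varepsilon(k,z)\to k\cdot\bar ak-z\quad\text{in }C^\infty_{\rm loc}\big(\mathbb R^d\times(\mathbb C\setminus[0,\infty))\big).\tag{15}$$

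## 3. The local density of states

**Lemma 4.** There are constants $c_1,C_1>0$ with the following property. Suppose $\tilde\rho(0)\le\Theta$ w.o.p., uniformly over a set of values of $\eta$, where $\Theta=\Theta(\varepsilon,\eta)$ is deterministic. Then, for small $\varepsilon$ and each such $\eta$ with $\Theta\varepsilon^d/\eta\le c_1$:

1. $\|\psi-1\|^2\le\mathbb E\|D_0U\|^2\le C_1(\Theta\varepsilon^d/\eta+\vartheta(\varepsilon)^2)\le1$.
2. On each ray from $0$ in $B_{2k_0}$, the function $\operatorname{Re}b$ takes each value in $[-\frac12,\frac12]$ at most once. For every $t>0$, the part of the ray where $|\operatorname{Re}b|\le t$ has length at most $C_1t$.
3. $\mathbb E\rho\le C_1$.

*Proof.* By (8), (7) and (3),
$$\mathbb E\|D_0U\|^2\lesssim\mathbb E\Big[Y^4\Big(\frac{\varepsilon^d\tilde\rho}\eta+\vartheta(\varepsilon)^2\Big)\big([U]_1^2+|b|^2\big)\Big].$$
We may replace $\tilde\rho$ by $\Theta$ at negligible cost. By stationarity and (1),
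$$\mathbb E\big[Y^4[U]_1^2\big]\lesssim\mathbb E\big[(\operatorname{av}_{B_1}Y^4)\,[U]_2^2(0)\big]\lesssim\|\psi\|^2 .$$
With (13) this gives
$$\|\psi-1\|^2\le\mathbb E\|D_0U\|^2\lesssim\big(\Theta\varepsilon^d/\eta+\vartheta(\varepsilon)^2\big)\big(1+\|\psi-1\|^2\big).$$
For small $c_1$, absorption proves part 1.

After decreasing $c_1$, identity (14) gives $k\cdot\partial_k\operatorname{Re}b\ge\frac12$ wherever $|\operatorname{Re}b|\le\frac12$. These levels can thus only be crossed upwards, with slope at least $1/(4k_0)$. This proves part 2.

By (9), (13) and parts 1 and 2,
$$\mathbb E\rho\lesssim\int_{B_{2k_0}}\frac{\eta\,dk}{(\operatorname{Re}b)^2+\eta^2}\lesssim1.\qquad∎$$

**Proposition 5.** Let $\alpha=(\varepsilon^d/\eta)^{1/2}$. Uniformly for $\varepsilon^d\le\eta\le1$,
$$\rho\prec1,\qquad X_j\prec\alpha+\varepsilon^{j+1},\qquad\rho-\mathbb E\rho\prec\alpha+\varepsilon .$$

*Proof.* Fix a small $\delta>0$. Suppose $\rho\prec1$ for $\eta\ge\varepsilon^\beta$, where $\beta\le d-3\delta$. This is trivial for $\beta=0$.

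The function $\eta\mapsto\eta\rho$ is nondecreasing, by the spectral theorem. Hence for $\eta\ge\varepsilon^{\beta+\delta}$ we have $\rho\prec\varepsilon^{-\delta}$ and $\varepsilon^d\tilde\rho/\eta\prec\varepsilon^\delta$. Lemma 4 gives $\mathbb E\rho\le C_1$, and (7) gives $X_0^2\prec\varepsilon^\delta$.

Let $u=Rg$. By (8), truncation, and $\|\nabla u\|^2\lesssim1+\|u\|^2$,
$$|Du|^2\lesssim\int X_0^2[\nabla u]_\varepsilon^2\,dy\lesssim\varepsilon^{\delta/2}(1+\|u\|^2)+\text{negligible}.\tag{16}$$
By (G), the finite number $n_p=\mathbb E[\|u\|^p]^{1/p}$ satisfies
$$n_p\le(C_1/\eta)^{1/2}+C_p\varepsilon^{\delta/4}(1+n_p).$$
Thus $\rho\prec1$ for $\eta\ge\varepsilon^{\beta+\delta}$.

Finitely many such steps reach $\eta=\varepsilon^{d-3\delta}$. Monotonicity then gives $\rho\prec\varepsilon^{-3\delta}$ on $[\varepsilon^d,1]$. Since $\delta$ is arbitrary, $\rho\prec1$.

The bound on $X_j$ now follows from (7). Inserting it in the first inequality of (16) gives $\|u-\mathbb Eu\|\prec(\alpha+\varepsilon)\eta^{-1/2}$, which implies the last claim. ∎

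## 4. The effective polynomial

**Lemma 6.** Let $n=2d+1$ and fix $\delta>0$. Then
$$\partial_z^nb(k,1+i\eta)\prec\varepsilon^d\eta^{-n}\qquad\text{for }\varepsilon^{d-\delta}\le\eta\le1 .$$
Moreover, $\partial_z^nb\prec\varepsilon^d$ on compact subsets of $\mathbb C\setminus[0,\infty)$.

*Proof.* Let $H^\perp\ge0$ be the operator obtained by restricting the form of $H_k$ to mean-zero fields. Subtracting the equations for $\psi(z)$ and $\psi(-1)$ gives
$$\psi(z)-1=(H^\perp+1)(H^\perp-z)^{-1}(\psi(-1)-1).$$
Put $\psi_j=\partial_z^j\psi/j!$. By the spectral theorem and (12), there is a positive measure $\nu$ on $[0,\infty)$ such that
$$\partial_zb=-1-\int\frac{d\nu(\lambda)}{(\lambda-z)^2},\qquad\|\psi_j-\mathbb E\psi_j\|^2=\int\frac{d\nu(\lambda)}{|\lambda-z|^{2j+2}}.\tag{17}$$

Let $x_j=\eta^j\|\psi_j-\mathbb E\psi_j\|$ and $y_j=\eta^j\|\nabla^k\psi_j\|$. By (17), $x_j\le x_{j-1}$. Proposition 5, Lemma 4 and (13) give $y_0\lesssim1$.

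For $j\ge1$, the field $\psi_j$ has mean zero and $(H_k-z)\psi_j-\psi_{j-1}$ is constant. Testing with $\psi_j$ gives $y_j\lesssim x_{j-1}$.

With $U_j=e^{ik\cdot x}\psi_j$, differentiating $D_0U=-RV_0U$ in $z$ gives
$$D_0U_j=-\sum_{l=0}^jR^{l+1}V_0U_{j-l}.$$
As in (11), $x_j^2\le\eta^{2j}\mathbb E\|D_0U_j\|^2$. By (8), Proposition 5 and truncation,
$$x_j\prec\varepsilon^{j+1}+\sum_{l=0}^j(\alpha+\varepsilon^{l+1})\,y_{j-l}.$$
Induction on $j$ gives $y_j\prec\alpha+\varepsilon^j$ and $x_j\prec\alpha+\varepsilon^{j+1}$.

In particular $x_d\prec\alpha$, which says $\int|\lambda-z|^{-n-1}d\nu\prec\varepsilon^d\eta^{-n}$. By (17) this proves the first claim. The second follows from the case $\eta=1$, since $|\lambda-z|\gtrsim|\lambda-1-i|$ on the compact sets in question. ∎

Let $q_\varepsilon(k,\cdot)$ be the Taylor polynomial of $b_\varepsilon(k,\cdot)$ at $z=-1$, of degree $n-1$. It has real coefficients and is even in $k$. By (15), $q_\varepsilon\to k\cdot\bar ak-z$ in $C^\infty_{\rm loc}$.

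Integrate Taylor's remainder along the path $-1\to1+i\to1+i\eta$. By Lemma 6, the vertical part contributes $\prec\varepsilon^d\int_\eta^1ds/s$. Thus $b-q_\varepsilon\prec\varepsilon^d$ in both regions of Lemma 6. Since $|b|\ge\eta$, for $\varepsilon^{d-\delta}\le\eta\le1$ we obtain
$$|b(k,1+i\eta)-q_\varepsilon(k,1)|\lesssim_\delta\eta,\qquad|m(k,1+i\eta)|\lesssim_\delta\frac1{|q_\varepsilon(k,1)|+\eta}.\tag{18}$$

For $|k|\le2$ and small $\varepsilon$, we have $\partial_zq_\varepsilon\le-\frac12$ on $[-5\Lambda,5\Lambda]$, and $q_\varepsilon(k,\cdot)$ has exactly one root $\lambda_\varepsilon(k)$ there. This root converges to $k\cdot\bar ak$ in $C^\infty$. Put $\ell_\varepsilon(k)=\varepsilon^2\lambda_\varepsilon(k/\varepsilon)$.

**Lemma 7.** There is an even real polynomial $P=k\cdot\bar ak+O(|k|^4)$, of degree at most $d+1$, such that $\ell_\varepsilon-P\prec\varepsilon^{d+2}$ on $\{|k|\le2\varepsilon\}$.

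*Proof.* For $s\in[\frac12,1]$, scaling gives $b_{s\varepsilon}(k,z)=s^{-2}b_\varepsilon(sk,s^2z)$. Hence
$$q_{s\varepsilon}(k,z)-s^{-2}q_\varepsilon(sk,s^2z)\prec\varepsilon^d\qquad\text{for }z\in[-2,-1].$$
The left side is a polynomial in $z$ of bounded degree, so the bound holds for all bounded $z$. Therefore $\lambda_{s\varepsilon}(k)-s^{-2}\lambda_\varepsilon(sk)\prec\varepsilon^d$.

This difference is bounded in every $C^N$. By interpolation with $N$ arbitrarily large, each of its derivatives is also $\prec\varepsilon^d$. Equivalently,
$$\partial_k^j(\ell_{s\varepsilon}-\ell_\varepsilon)\prec\varepsilon^{d+2-j}\qquad\text{on }\{|k|\le2s\varepsilon\}.$$

For $j\le d+1$, summing over smaller dyadic scales shows that $\partial_k^j\ell_\varepsilon(0)$ converges, with error $\prec\varepsilon^{d+2-j}$. Let $P$ have these limits as its derivatives at $0$. For $j=d+2$, summing over larger scales gives $\partial_k^{d+2}\ell_\varepsilon\prec1$ on $\{|k|\le2\varepsilon\}$. Taylor's formula proves the estimate. The form of $P$ follows from evenness and $\lambda_\varepsilon\to k\cdot\bar ak$. ∎

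## 5. Reaching the Rayleigh scale

We now remove the losses $\varepsilon^{-\delta}$. Set $\eta_1=\varepsilon^{d-1/4}$ and $z_1=1+i\eta_1$.

**Lemma 8.** Let $h,h'$ be fixed Schwartz functions and let $s\in[0,1]$. Let $z=1\pm i\eta$ and $z'=1\pm i\eta'$, with any signs and with $\eta,\eta'\in[\varepsilon^d,\eta_1]$. Then $W=\langle R^{(s)}(z')h',R(z)h\rangle$ satisfies
$$\sqrt{\eta\eta'}\,(W-\mathbb EW)\prec\varepsilon^{1/8}.$$

*Proof.* For $h_x=h(\cdot-x)$ put $\Phi_{h,x}^2=w*|g*Rh_x|^2+w(\cdot-x)$. By duality, (6) and Proposition 5, we have $\|Rh_x\|^2\prec1/\eta$. Together with (5) and (3), this gives
$$\|Rh_x\|_{w,y}\lesssim\Phi_{h,x}(y),\qquad[\nabla Rh_x]_\varepsilon\lesssim Y\Phi_{h,x},\qquad\|\Phi_{h,x}\|^2\prec1/\eta.\tag{19}$$
Let $\mathcal G(x,x')=\langle g_x,R(z_1)g_{x'}\rangle$ and $F=\mathcal G-\mathbb E\mathcal G$.

*Step 1: the mean kernel.* The kernel $\mathbb E\mathcal G$ has symbol $\chi^2m(\cdot,z_1)$. The level sets $\{q_\varepsilon(\cdot,1)=t\}$, $|t|\le\frac12$, converge smoothly to ellipsoids. Use (ST) on these sets, and Hausdorff–Young on the rest of $B_{2k_0}$. By (18) and the coarea formula,
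$$\int\chi^2|m||\hat f|^2\lesssim|\log\varepsilon|\,\|f\|_{L^{6/5}}^2,\qquad\int\chi^2|m|\lesssim|\log\varepsilon| .$$
So $\mathbb E\mathcal G$ and its imaginary part have norm $\prec1$ from $L^{6/5}$ to $L^6$, and $\mathbb E\mathcal G\prec1$ pointwise.

Applying this operator to a Schwartz function whose Fourier transform is $1$ on $B_{2k_0}$ gives $\|\mathbb E\mathcal G(\cdot,x)\|_{L^6}\prec1$. Since $\|v\|_{L^4}^4\le\|v\|_{L^2}\|v\|_{L^6}^3$, we conclude that
$$\|\mathbb E\mathcal G(\cdot,x)\|_{L^4}^4\prec\eta_1^{-1/2}.$$

*Step 2: its fluctuation.* Suppose $F\prec\Theta$ pointwise. This holds trivially with $\Theta=1/\eta_1$. We have $\|F(\cdot,x)\|^2\prec1/\eta_1$. Step 1 and truncation then give, at $z=z_1$,
$$\|\Phi_{g,x}\|_{L^4}^4\lesssim1+\|\mathcal G(\cdot,x)\|_{L^4}^4\prec\eta_1^{-1/2}+\Theta^2/\eta_1 .$$
By (8), (19), truncation and Cauchy–Schwarz,
$$|D\mathcal G(x,x')|^2\lesssim\varepsilon^d\int Y^4\Phi_{g,x}^2\Phi_{g,x'}^2\prec\varepsilon^{d/2}+\varepsilon^{1/4}\Theta^2 .$$
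Thus (G) improves $\Theta$ to $\varepsilon^{d/4}+\varepsilon^{1/8}\Theta$. Finitely many iterations give
$$F\prec\varepsilon^{d/4}.\tag{20}$$

*Step 3: a weighted operator bound.* Return to the $z$ of the lemma. The resolvent identity gives
$$|\langle g_x,(R(1+i\eta)-R(z_1))g_{x'}\rangle|\le\eta_1\|R(z_1)g_x\|\,\|R(z)g_{x'}\|\prec\varepsilon^{-1/8}.$$
Hence $\Phi_{g,x}\prec\varepsilon^{-1/8}$ pointwise. By (19), $|g*Rh(x)|\lesssim\|Rg_x\|_w\prec\varepsilon^{-1/8}$.

Put $\Psi=(w*\Phi_{h,0}^2)^{1/2}$. Then $\Psi\prec\varepsilon^{-1/8}$ pointwise and $\|\Psi\|^2\prec\varepsilon^{-d}$. By truncation,
$$\|\Psi\|_{L^3}^2\prec\varepsilon^{-2d/3-1/12}\le\varepsilon^{-3d/4}.$$

Let $T$ denote convolution with $g$. The operator $TR(z_1)R(z_1)^*T$ has kernel $\eta_1^{-1}\operatorname{Im}\mathcal G$. After multiplying by $\Psi$ on both sides, bound its mean part by Step 1 and Hölder's inequality. Bound its fluctuating part in Hilbert–Schmidt norm by (20) and truncation. The result is
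$$\eta_1\|\Psi TR(z_1)\|^2\prec\varepsilon^{-3d/4}+\varepsilon^{d/4}\varepsilon^{-d}.$$
By the spectral theorem, $R(z)^*=R(z_1)B$ with $\|B\|\le\eta_1/\eta$. Therefore
$$\|\Psi TR(z)^*\|^2\prec\eta_1\eta^{-2}\varepsilon^{-3d/4}.\tag{21}$$

*Step 4: conclusion.* Apply (G) to the pair $(\xi,\xi')$. By symmetry it suffices to bound the derivative falling on $R(z)$. With $f=R^{(s)}(z')h'$, this derivative is $-\langle R^*f,V_yRh\rangle$, and $\|f\|^2\prec1/\eta'$. By (8), (3), (5) and (19), its squared $L^2(dy)$ norm is at most
$$C\int Y^4\Phi_{h,0}^2\Big(\varepsilon^d\,w*|TR^*f|^2+\vartheta(\varepsilon)^2\|f\|^2\Big)dy .$$
Remove $Y^4$ by truncation, and use (21) and (19). The expression is
$$\prec(\eta\eta')^{-1}\big(\varepsilon^{d/4}\eta_1/\eta+\varepsilon^2\big)\lesssim(\eta\eta')^{-1}\varepsilon^{1/4}.\qquad∎$$

**Proposition 9.** There is $K_*\ge1$ such that, for small $\varepsilon$ and uniformly for $K_*\varepsilon^d\le\eta\le1$, we have $\tilde\rho(0)\le C$ w.o.p. and all conclusions of Lemma 4 hold with $\Theta=C$. Moreover,
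$$\|\psi-1\|^2\lesssim\varepsilon^d/\eta+\vartheta(\varepsilon)^2,\qquad b(k,z)=k\cdot\bar ak-z+o(1).\tag{22}$$

*Proof.* Use Proposition 5 for $\eta\ge\eta_1$, and Lemma 8 with $s=1$ for $\eta\le\eta_1$. They give $\rho-\mathbb E\rho\prec\varepsilon^{1/8}$ on all of $[\varepsilon^d,1]$. Hence $\tilde\rho(0)\le2+\|w\|_{L^1}\mathbb E\rho$ w.o.p.

We may assume $C_1\ge\|g\|^2$. Choose $K_*$ with $2+2C_1\|w\|_{L^1}\le c_1K_*$. For $\eta\ge K_*\varepsilon^d$, Lemma 4 shows that $\mathbb E\rho\le2C_1$ implies $\mathbb E\rho\le C_1$. The function $\eta\mapsto\mathbb E\rho$ is continuous and is at most $C_1$ at $\eta=1$. It is therefore at most $C_1$ throughout.

It remains to prove the second part of (22). By (12), $|\partial_zb+1|\le\|\psi-1\|^2$. Integrate from $1+i$ and use (15). ∎

**Proof of Theorem 2, parts 1 and 2.** Let $k$ be small and $C|k|^d\le\eta\le1$, with $C$ large. By (22) and the intermediate value theorem, there is $\varepsilon\in[|k|/2,2\sqrt\Lambda|k|]$ such that
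$$\operatorname{Re}b_\varepsilon(k/\varepsilon,1+i\eta)=0 .$$
By (13), $\eta\operatorname{Im}m=\|\psi\|^{-2}$ at this point. Therefore
$$\int\frac{(\lambda-\varepsilon^2)^2}{(\lambda-\varepsilon^2)^2+\varepsilon^4\eta^2}\,d\mu_k=1-\|\psi\|^{-2}\lesssim\vartheta(|k|)^2+|k|^d/\eta .$$
The same bound holds for $\mu_k(|\lambda-\varepsilon^2|>\varepsilon^2\eta)$, which is thus at most $1/10$.

Since $\varepsilon^2\eta\ge|k|^{d+2}$, the integral defining $\lambda_*$ has opposite signs at the two points $\varepsilon^2\pm2\varepsilon^2\eta$. So $|\lambda_*-\varepsilon^2|\le2\varepsilon^2\eta$.

This proves part 1 for $h=12\Lambda|k|^2\eta$. For smaller $h$ the claim is trivial. For larger $h$ it follows from the case $\eta=1$, because $|k|^d\lesssim\vartheta(|k|)^2$.

Now take $\eta=|k|^{d-\delta}$. By (18), $|q_\varepsilon(k/\varepsilon,1)|\lesssim\eta$, so $|\ell_\varepsilon(k)-\varepsilon^2|\lesssim\varepsilon^2\eta$. Lemma 7 gives part 2. ∎

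## 6. The damping law

For a solution of $(L-z)u=f$ on $\mathbb R^d$ with $|z-1|\le\varepsilon$, put
$$\mathcal N(u)=\|u\|_w+\varepsilon^{-1/2}\Big(\|f\|_w+\sum_{\varepsilon\le r\le1}r[f]_r(0)\Big).$$

**Lemma 10.** Let $\zeta_\varepsilon$ be the best random constant such that all these solutions satisfy
$$\big[\nabla u-\mathcal W(\cdot/\varepsilon)\nabla(g*u)(0)\big]_\varepsilon(0)\le\zeta_\varepsilon\,\mathcal N(u).$$
Then $\zeta_\varepsilon\lesssim Y(0)$, and $\zeta_\varepsilon\to0$ almost surely.

*Proof.* The functions $p\cdot x+\phi_p$ are $a$-harmonic on $\mathbb R^d$. The definition of $Y$ and the ergodic theorem give $[\mathcal W]_1(0)\lesssim Y(0)$. With (3), this proves the bound.

Fix a realization satisfying (H), and take any sequence with $\varepsilon\to0$ and $\mathcal N(u_\varepsilon)\le1$. Along a subsequence, $u_\varepsilon\to\bar u$ strongly in $L^2_{\rm loc}$ and weakly in $L^2(w\,dx)$, where $-\nabla\cdot\bar a\nabla\bar u=\bar u$. The function $\bar u$ is smooth and tempered, with Fourier support in $S$. Hence $g*\bar u=\bar u$, and $\nabla(g*u_\varepsilon)(0)\to p:=\nabla\bar u(0)$.

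The function
$$v_\varepsilon=u_\varepsilon-\bar u(0)-p\cdot x-\varepsilon\phi_p(\cdot/\varepsilon)$$
solves $Lv_\varepsilon=zu_\varepsilon+f$, and $\limsup\theta^{-1}[v_\varepsilon]_\theta=O(\theta)$. By (2) and (4), $\limsup[\nabla v_\varepsilon]_\varepsilon=O(Y(0)\theta)$. Let $\theta\to0$. ∎

**Lemma 11.** Fix real $K,K'$ with $|K|,|K'|\ge K_*$, and let $z=1+iK\varepsilon^d$ and $z'=1+iK'\varepsilon^d$. Uniformly over $k$ with $|b(k,z)|+|b(k,z')|\le\varepsilon^{1/2}$,
$$\langle\psi(k,z')-1,\psi(k,z)-1\rangle=\varepsilon^d\!\int\chi(p)^2\,\overline{m(p,z')}\,m(p,z)\Big(Q(p,k)+O\big(|KK'|^{-1/2}\big)\Big)\frac{dp}{(2\pi)^d}+o(1).$$
The constant in $O(\cdot)$ does not depend on $K,K'$.

*Proof.* We argue along an arbitrary sequence $\varepsilon\to0$, $k=k_\varepsilon$. By (22), $k\cdot\bar ak\to1$, so $\chi(k)=1$.

*Step 1: an averaging principle.* By Proposition 9 and stationarity,
$$\mathbb E\|U\|_w^2+\mathbb E\int\|D_yU\|_w^2\,dy\lesssim1 .$$
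Gross's inequality shows that $\mathcal U=1+\|U\|_w^2+\|U'^{(s)}\|_w^2$ is uniformly integrable. Also $\mathcal U\le\varepsilon^{-C}$.

Let $Z,n$ be jointly stationary fields, depending on $\varepsilon$, such that
$$|Z|\lesssim Y^4+(Y^{(s)})^4,\qquad|n(0)|+\sup_{B_1}|\nabla n|\lesssim\mathcal U .$$
Suppose that $\operatorname{av}_{B_\theta}Z$ converges in probability to a constant $\bar Z$ for each $\theta>0$. Then
$$\mathbb E[Zn]=\bar Z\,\mathbb En+o(1).\tag{23}$$
Indeed, by stationarity,
$$\mathbb E[Zn]=\mathbb E\big[n(0)\operatorname{av}_{B_\theta}Z\big]+O\big(\theta\,\mathbb E[\mathcal U\operatorname{av}_{B_\theta}|Z|]\big).$$
Use (1) and uniform integrability, and then let $\theta\to0$. The same argument gives $|\mathbb E[Zn]|\lesssim1$ uniformly in $s$.

*Step 2: one cell radiates as a dipole.* Let $N=\nabla(g*U)$. For $\|f\|=1$ we have $\langle f,D_0U\rangle=-\langle R^*f,V_0U\rangle$. By (6) and Lemma 3,
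$$\mathcal N(\varepsilon^{d/2}R^*f)\lesssim\tilde\rho(0)^{1/2},\qquad\mathcal N(U)\lesssim1+\|U\|_w .$$
Apply Lemma 10 to both gradients in $\langle R^*f,V_0U\rangle$. This gives
$$D_0U=\varepsilon^{d/2}\sum_{i,j}M_{ij}N_j(0)\,R\partial_ig+\mathcal E,\qquad\|\mathcal E\|^2\lesssim\zeta_\varepsilon^2Y(0)^2\tilde\rho(0)\big(1+\|U\|_w^2\big).$$
We know that $\tilde\rho(0)\le C$ w.o.p. and $\mathbb E[\zeta_\varepsilon^2Y(0)^2]\to0$. Apply (23) with $Z$ the stationary extension of $\zeta_\varepsilon^2Y(0)^2$ and with $n(y)=1+\|U\|_{w,y}^2$. It gives $\mathbb E\|\mathcal E\|^2\to0$.

*Step 3: factorization.* By (11) and Step 2, the covariance equals, up to $o(1)$,
$$\int_0^1\sum_{i,j,i',j'}\mathbb E\Big[M_{i'j'}^{(s)}M_{ij}\;\overline{N_{j'}'^{(s)}(0)}N_j(0)\;\varepsilon^d\big\langle R^{(s)}(z')\partial_{i'}g,R(z)\partial_ig\big\rangle\Big]ds .$$
Since $|M|\lesssim Y(0)^2$, Lemma 8 and truncation allow us to replace the last factor by its mean. By (9) and (22), that mean is bounded and equals
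$$\varepsilon^d\int\chi^2p_{i'}p_i\,\overline{m(p,z')}\,m(p,z)\big(1+O(|KK'|^{-1/2})\big)\frac{dp}{(2\pi)^d}.$$
The ergodic theorem and (23) then allow us to replace $M_{i'j'}^{(s)}M_{ij}$ by its mean.

Finally, $\mathbb EN(0)=ik$ and $\operatorname{Var}N(0)\lesssim\|\psi-1\|^2$. So the middle factor has mean $k_{j'}k_j+O(|KK'|^{-1/2})$. Dominated convergence in $s$ completes the proof. ∎

**Proof of Theorem 2, part 3.** Fix $K\ge K_*$ and a large $K_0\ge2K$. Throughout, $\varepsilon$ is small depending on $K_0$. Write
$$z=1+iK\varepsilon^d,\quad z_0=1+iK_0\varepsilon^d,\quad b=b(\cdot,z),\quad b_0=b(\cdot,z_0).$$
By (12), $|b-b_0|\lesssim K_0\varepsilon^d$.

For $\omega\in S$, let $I_\omega$ be the set of $r>0$ with $|r\omega|\le2k_0$ and $|\operatorname{Re}b_0(r\omega)|\le\varepsilon$. We call the union of the segments $I_\omega\,\omega$ the *shell*. By Proposition 9 and (14), $I_\omega$ is an interval that shrinks uniformly to $\{1\}$. On it, $\operatorname{Re}b_0$ increases from $-\varepsilon$ to $\varepsilon$, and
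$$\partial_rb_0=2+O(K_0^{-1/2}),\qquad\operatorname{Im}b_0=-K_0\varepsilon^d\big(1+O(K_0^{-1})\big).\tag{24}$$

Lemma 11 applies to all $k$ in the shell. By part 2 of Lemma 4, the values of $p$ outside the shell contribute $O(\varepsilon^{d-1})$ to its integral. Since $|b_0|\gtrsim|b|+K_0\varepsilon^d$, the same sublevel estimate gives
$$K_0\varepsilon^d\int_{I_\omega}\frac{dr}{|b_0b|}\lesssim\log K_0.\tag{25}$$

*The imaginary part at $z_0$.* By (24),
$$\varepsilon^d\int_{I_\omega}|b_0|^{-2}dr=\frac\pi{2K_0}\big(1+O(K_0^{-1/2})\big).$$
Apply Lemma 11 with both parameters equal to $z_0$, and use (13). On the shell,
$$\operatorname{Im}b_0(k)=-\varepsilon^d\big(K_0+\gamma(k)+O(K_0^{-1/2})\big).\tag{26}$$

*From $z_0$ to $z$.* Use (12), Lemma 11 with $z'=\bar z_0$, and (25). On the shell,
$$b(k)=b_0(k)-(z-z_0)-\varepsilon^dJ(k)+O(\varepsilon^dK_0^{-1/3}),\tag{27}$$
where
$$J(k)=(z-z_0)\int_SQ(\omega,k)\int_{I_\omega}\frac{dr}{b_0b}\,d\sigma(\omega).$$
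By (25), $J$ is a quadratic form with coefficients $O(\log K_0)$. We claim that it is in fact small.

Put $\Delta=z-z_0+\varepsilon^dJ(\omega)$ and $\tilde b=b_0-\Delta$. Then $|\Delta|\asymp K_0\varepsilon^d$. On $I_\omega$, equation (27) gives $\tilde b=b+O(\varepsilon^dK_0^{-1/3})$. Since $\operatorname{Im}b\le-\varepsilon^d$, the function $\tilde b$ stays in the lower half-plane, and $\tilde b/b=1+O(K_0^{-1/3})$. By (24) and (25),
$$(z-z_0)\int_{I_\omega}\frac{dr}{b_0b}=\frac{z-z_0}2\int_{I_\omega}\frac{\partial_rb_0\,dr}{b_0\tilde b}+O(K_0^{-1/3}\log K_0).$$

The last integrand has primitive $\Delta^{-1}(\log\tilde b-\log b_0)$, with a single branch of the logarithm on the lower half-plane. At each endpoint of $I_\omega$, the difference of logarithms is $O(K_0\varepsilon^{d-1})$. Hence $J=O(K_0^{-1/4})$.

Combining this with (26) and (27), on the shell we have
$$b(k,z)=\operatorname{Re}b_0(k)-i\varepsilon^d\big(K+\gamma(k)\big)+O(\varepsilon^dK_0^{-1/4}).\tag{28}$$

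*The limit.* Now let $k\to0$ with $k/|k|\to e$. By (22) and the intermediate value theorem, choose $\varepsilon\in[|k|/2,2\sqrt\Lambda|k|]$ such that
$$\operatorname{Re}b_\varepsilon(k/\varepsilon,1+iK_*\varepsilon^d)=0 .$$
Then $k/\varepsilon\to\omega=e/\sqrt{e\cdot\bar ae}$. For each fixed $K_0$, the point $k/\varepsilon$ eventually lies in the shell.

Applying (28) with $K=K_*$ gives $\operatorname{Re}b_0(k/\varepsilon)=O(\varepsilon^dK_0^{-1/4})$. Apply (28) again with an arbitrary $K\ge K_*$. Letting first $k\to0$ and then $K_0\to\infty$, we obtain
$$\int\frac{d\mu_k(\lambda)}{(\lambda-\varepsilon^2)\varepsilon^{-d-2}-iK}=\frac{\varepsilon^d}{b_\varepsilon(k/\varepsilon,1+iK\varepsilon^d)}\longrightarrow\frac1{-i\gamma(\omega)-iK}.$$
The limit is the Stieltjes transform of the Cauchy law of width $\gamma(\omega)$, which is a point mass if $\gamma(\omega)=0$. By Vitali's theorem, convergence holds on the whole upper half-plane, so the laws converge weakly.

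By homogeneity of $\gamma$, the law of $(\lambda-\varepsilon^2)/|k|^{d+2}$ tends to the Cauchy law of width $\gamma(e)$. That law is symmetric, so the definition of $\lambda_*$ gives $\lambda_*(k)-\varepsilon^2=o(|k|^{d+2})$. This proves part 3. ∎

## 7. Proof of Theorem 1

**(a)** Let $\kappa=\varepsilon|k|$ be small. By part 2 of Theorem 2, $\lambda_*=\lambda_*(\varepsilon k)\asymp\kappa^2$. Hence
$$|\cos(t\sqrt\lambda/\varepsilon)-\cos(t\Omega_\varepsilon(k))|\lesssim\min\Big(1,\frac{t|\lambda-\lambda_*|}{\varepsilon\kappa}\Big).$$
Integrate the square against $\mu_{\varepsilon k}$, using part 1 of Theorem 2 and the layer-cake formula. The result is
$$\lesssim\vartheta(\kappa)^2+\frac{t\kappa^{d+1}}\varepsilon\lesssim\vartheta(\varepsilon)^2\langle k\rangle^2+\varepsilon^dt|k|^{d+1}.$$
This bound is trivial when $\kappa$ is not small. Now apply (10).

**(b)** We may assume $\delta<1$. For small $\kappa$, part 2 of Theorem 2 gives
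$$\big|\varepsilon^{-1}\tilde P(\varepsilon k)^{1/2}-\Omega_\varepsilon(k)\big|\lesssim_\delta\varepsilon^{d-\delta}|k|^{d+1-\delta}.$$
The other frequencies contribute $O(\varepsilon\|u_0\|_{H^1})$. Combine this with (a).

**(c)** Write $\lambda=\lambda_*(\varepsilon k)+\varepsilon^{d+2}x$ and $t=\tau\varepsilon^{-d}$. For bounded $x$ and $\tau$,
$$t\sqrt\lambda/\varepsilon=t\Omega_\varepsilon(k)+\frac{\tau x}{2\sqrt{k\cdot\bar ak}}+o(1).$$
By part 3 of Theorem 2, $x$ is asymptotically Cauchy of width $\gamma(k)$. Therefore
$$\mathcal C_t(k):=\int\cos(t\sqrt\lambda/\varepsilon)\,d\mu_{\varepsilon k}=e^{-\tau\Gamma(k)}\cos(t\Omega_\varepsilon(k))+o(1),\tag{29}$$
uniformly for bounded $\tau$ and for $k$ in compact subsets of $\mathbb R^d\setminus\{0\}$.

The Fourier transform of $\mathbb Eu_\varepsilon(t)$ is $\mathcal C_t\hat u_0$, so dominated convergence gives the first claim. By (10), the variance equals
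$$\int\Big(\tfrac12(1+\mathcal C_{2t})-\mathcal C_t^2\Big)|\hat u_0|^2dk .$$
By (29), the oscillating terms cancel and the bracket tends to $\frac12(1-e^{-2\tau\Gamma})$. This gives the second claim.

**(d)** Choose a closed annular sector $\mathcal A$, with nonempty interior and away from $0$, on which $|\hat u_0|\ge c$. On $\mathcal A$, the function $\Omega_\varepsilon$ is continuous and converges uniformly to $\sqrt{k\cdot\bar ak}$.

By (29), along each radial segment of $\mathcal A$ the function $\mathcal C_t$ alternates at least $ct-2$ times between values $\ge c$ and values $\le-c$. This holds uniformly for $t\le\tau\varepsilon^{-d}$. Hence $\int_{\mathcal A}|\nabla\mathcal C_t|\ge c't-C$.

On $\mathcal A$ we also have $|\nabla\mathcal C_t|\lesssim1+|\nabla(\mathcal C_t\hat u_0)|$. By Jensen's inequality, Plancherel's theorem and Cauchy–Schwarz,
$$\mathbb E\big[\||x|u_\varepsilon(t)\|^2\big]^{1/2}\ge\big\||x|\,\mathbb Eu_\varepsilon(t)\big\|=\|\nabla(\mathcal C_t\hat u_0)\|\ge c''t-C'.\qquad∎$$

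---

[BG] A. Benoit and A. Gloria, *Long-time homogenization and asymptotic ballistic transport of classical waves*, Ann. Sci. Éc. Norm. Supér. 52 (2019).
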